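# A sharp arithmetic transition for dispersion in the almost Mathieu operator

Claude

*Autonomous unpublished manuscript*

**Abstract.** The almost Mathieu operator with coupling $0<|\lambda|<1$ has purely absolutely continuous spectrum. We show that this regime contains a sharp dynamical transition at $|\lambda|=e^{-2\beta(\alpha)}$. Below it, $\|e^{-itH}\|_{\ell^1\to\ell^\infty}$ decays at the free rate $t^{-1/3}$, up to a power of $\log t$. Above it, there is no power-law decay. The same threshold governs Hölder continuity of the density of states and homogeneity of the spectrum. The decay follows from a general criterion for reflectionless Jacobi matrices, which also covers all subcritical analytic potentials with $\beta(\alpha)=0$.

## 1. Introduction

For a Jacobi matrix $J$ on $\ell^2(\mathbb Z)$, put $\Phi(t)=\|e^{-itJ}\|_{\ell^1\to\ell^\infty}$. The free operator has $\Phi(t)\asymp t^{-1/3}$. We ask which almost periodic operators with absolutely continuous spectrum disperse in the same way. The main example is the almost Mathieu operator
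$$(H_x\psi)(n)=\psi(n+1)+\psi(n-1)+2\lambda\cos 2\pi(x+n\alpha)\,\psi(n).$$
Here $\alpha$ is irrational with continued fraction denominators $q_j$, and
$$\beta=\beta(\alpha)=\limsup_j q_j^{-1}\log q_{j+1}.$$
For $|\lambda|<1$ the spectrum is purely absolutely continuous [A1]. By minimality, $\Phi(t)$ does not depend on $x$.

We write $\Sigma$ for the spectrum, $N$ for the density of states measure, and $\mu_n$ for the spectral measure of $\delta_n$. The set $\Sigma$ is *homogeneous* if $|\Sigma\cap[E-r,E+r]|\ge cr$ for all $E\in\Sigma$ and small $r$.

### Previous results

*Dispersion.*

- Periodic operators satisfy $\Phi(t)\le Ct^{-1/3}$ [DFY].
- Black, Damanik, Fillman and Young [BDFY] proved $\Phi(t)\le C_\eta t^{-1/3+\eta}$ for limit-periodic operators in the Pastur–Tkachenko class.
- Bambusi and Zhao [BZ] proved $\Phi(t)\le Ct^{-1/3}e^{C(\log\log t)^2}$ for analytic quasi-periodic potentials. They assume that the frequency is Diophantine and that the potential is small in terms of the frequency.
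- For subcritical potentials and Diophantine frequency, Wang and Zhou [WZ] obtained sharp decay of the *diagonal* entries of $e^{-itH}$.

*Regularity for the almost Mathieu operator.*

- Han and Schlag [HS] proved that $N$ is Hölder, with a small exponent, when $|\log|\lambda||>4\beta$.
- Avila, Last, Shamis and Zhou [ALSZ] proved that $N$ is not Hölder and $\Sigma$ is not homogeneous when $|\log|\lambda||<\frac23\beta$. This excludes power-law decay in that range [WZ].
- Kotani, Simon and Damanik–Goldstein–Lukić raised the question of when $\Sigma$ is homogeneous (see [ALSZ, LYZZ]). Homogeneity and exponential gap decay are known for $\beta=0$, $|\lambda|\neq1$ [LYZZ], and for $\beta>0$ under non-sharp conditions on the coupling [LS].

### New results

**Theorem A.** *Let $\alpha$ be irrational and $0<|\lambda|<1$.*

*(a) If $|\lambda|<e^{-2\beta}$, then $\Phi(t)\le Ct^{-1/3}(\log t)^{5/2}$ for $t\ge2$.*

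*(b) If $|\lambda|>e^{-2\beta}$, then $\limsup_{t\to\infty}(\log t)^A\Phi(t)=\infty$ for some $A<\infty$.*

Part (a) is new even for the golden mean, where it covers every $|\lambda|<1$.

**Theorem B.** *Let $\alpha$ be irrational and $\lambda\ne0$.*

*(a) If $|\log|\lambda||>2\beta$, then the gaps are exponentially small in their labels, $\Sigma$ is homogeneous, and $N$ is Hölder with every exponent below $1/2$.*

*(b) If $0<|\log|\lambda||<2\beta$, then $\Sigma$ is not homogeneous and $N$ is not Hölder with any exponent.*

A *gap* is a component of $\mathbb R\setminus\Sigma$, the two unbounded ones included. Let $\nu(\delta)$ be the number of gaps of length at least $\delta$. Let $g$ be the Green function of $\widehat{\mathbb C}\setminus\Sigma$ with pole at infinity.

**Theorem C.** *Let $J$ be a bounded Jacobi matrix, with off-diagonal entries $a_n\ge c>0$, which is reflectionless on $\Sigma$. Assume that $\nu(\delta)=\delta^{-o(1)}$ as $\delta\to0$. Assume also that for some $0<\tau\le1/3$,*
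$$\mu_n(I)\le C|I|^\tau\ \text{ for all $n$ and all intervals $I$},\qquad g(z)\le C\operatorname{dist}(z,\Sigma)^\tau .$$
*Then $\Phi(t)\le C\,\nu(t^{-100/\tau})^{3/2}\,(\log t)\,t^{-\tau}$ for $t\ge2$.*

The Hölder condition on $\mu_n$ is necessary for decay at the rate $t^{-\tau}$, because
$$\mu_n([E-r,E+r])\le 2r\int_0^\infty e^{-rt}\,\Phi(t)\,dt. \tag{1}$$

**Corollary D.** *The bound $\Phi(t)\le Ct^{-1/3}(\log t)^{1+3d/2}$, $t\ge 2$, holds in the following cases.*

1. *The potential is $v(x+n\alpha)$, where $v$ is real analytic on $\mathbb T$, $\beta(\alpha)=0$, and every $E\in\Sigma$ is subcritical in the sense of [A2]. Here $d=1$.*
2. *The potential is $v(x+n\alpha)$, where $\alpha\in\mathbb T^d$ is Diophantine and $v$ is real analytic and sufficiently small.*
3. *$J$ is in the Pastur–Tkachenko class. Here $d=1$.*

Cases 2 and 3 improve the main theorems of [BZ] and [BDFY].

We do not treat the borderline $|\lambda|=e^{-2\beta}$, and we prove no matching lower bound in Theorem A(a). The threshold $2\beta$ also appears in localization at completely resonant phases [L]; we do not use that result.

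Throughout, $c$ and $C$ are positive constants that may depend on the operator.

## 2. Reflectionless operators

For $z\notin\Sigma$, let $\psi_\pm$ be nonzero solutions of $J\psi=z\psi$ that are square summable at $\pm\infty$, and let $W$ be their Wronskian. The resolvent has entries
$$G(n,m;z)=\psi_+(n)\psi_-(m)/W,\qquad n\ge m.$$
The half-line Weyl functions
$$r_n^+=-\frac{\psi_+(n+1)}{a_n\psi_+(n)},\qquad r_n^-=-\frac{\psi_-(n)}{a_n\psi_-(n+1)}$$
are Cauchy transforms of probability measures on the convex hull of $\Sigma$. *Reflectionless* means that their boundary values satisfy $a_n^2r_n^+\overline{r_n^-}=1$ a.e. on $\Sigma$, for all $n$.

Since $1/G(n,n)=1/r_n^--a_n^2r_n^+$, the function $\xi_n=\pi^{-1}\arg G(n,n;\cdot+i0)\in[0,1]$ then equals $\frac12$ a.e. on $\Sigma$. The exponential Herglotz representation gives
$$\frac{d}{dz}\log G(n,n;z)=\int_{\mathbb R\setminus\Sigma}\frac{\xi_n(x)-\frac12}{(x-z)^2}\,dx. \tag{2}$$

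For $E\in\Sigma$, define the set of *empty scales*
$$\mathcal B_E=\{s\ge0:\ E-e^{-s}\notin\Sigma\ \text{ and }\ E+e^{-s}\notin\Sigma\}.$$

**Lemma 1.** *If $J$ is reflectionless on $\Sigma$, $E\in\Sigma$ and $X\ge0$, then*
$$|G(n,n;E+ie^{-X})|\le2\exp\left(\tfrac12X+\tfrac12|\mathcal B_E\cap[0,X]|\right).$$
*In particular, if $|\mathcal B_E\cap[0,X]|=o(X)$ uniformly in $E$, then the $\mu_n$ are uniformly Hölder with every exponent below $1/2$.*

*Proof.* Put $\epsilon=e^{-X}$ and $k(r)=\frac r{r^2+\epsilon^2}-\frac r{r^2+1}$. Since $|G(n,n;E+i)|\le1$, integrating (2) gives
$$\log|G(n,n;E+i\epsilon)|\le\tfrac12\int_0^\infty k(r)\left(\mathbf 1_{E+r\notin\Sigma}+\mathbf 1_{E-r\notin\Sigma}\right)dr.$$
The sum of the two indicators is at most one plus their product. Also $\int_0^\infty k=X$ and $0\le k\le\min(r\epsilon^{-2},r^{-1},r^{-3})$. This proves the bound. The last claim follows from $\mu_n([E-\epsilon,E+\epsilon])\le2\epsilon|G(n,n;E+i\epsilon)|$. ∎

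For the rest of this section, assume the hypotheses of Theorem C. Let $g(w,z)$ be the Green function with pole at $z$, and let $\omega_z$ be harmonic measure. Then
$$g(w,z)=g(z)-\log|w-z|+\int\log|w-y|\,d\omega_z(y). \tag{3}$$
For $z$ in a fixed bounded set, this gives $g(w,z)\le C+\log^+(1/|w-z|)$. Harnack's inequality gives $g(w)\ge c|\operatorname{Im}w|$ on bounded sets. The maximum principle outside the disc $|w-z|\le\frac12\operatorname{Im}z$ therefore yields
$$g(x,z)\le C(\operatorname{Im}z)^{-2}g(x)\le C(\operatorname{Im}z)^{-2}\operatorname{dist}(x,\Sigma)^\tau,\qquad x\in\mathbb R. \tag{4}$$

The next lemma is a form of the Sodin–Yuditskii factorization [SY]. We give a direct proof.

**Lemma 2.** *For $n\ge m$ there are signs $\sigma_j$ and points $\zeta_j$ in the bounded gaps, at most two per gap, such that for $\operatorname{Im}z>0$,*
$$\log|G(n,m;z)|=\tfrac12\log|G(n,n;z)G(m,m;z)|-(n-m)g(z)+\tfrac12\sum_j\sigma_jg(z,\zeta_j). \tag{5}$$

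*Proof.* Put
$$B=\frac{G(n,m)^2}{G(n,n)G(m,m)}=\frac{\psi_+(n)\psi_-(m)}{\psi_-(n)\psi_+(m)}=\prod_{k=m}^{n-1}a_k^2r_k^+r_k^- .$$
Then $|B|=1$ a.e. on $\Sigma$, and $\arg B$ is bounded in the upper half-plane. Each diagonal entry of $G$ has positive derivative on the gaps. Hence the zeros and poles of $B$ have total multiplicity at most two in each bounded gap. There are none in the unbounded gaps.

Let $E_-=\min\Sigma$ and $F(z)=\mathrm{const}\cdot(z-E_-)^{2(n-m)}B(z)$, normalized by $F(\infty)=1$. Then $\log F(z)=\int\xi(x)(x-z)^{-1}dx$. Here $\xi$ is bounded, real and supported in the convex hull of $\Sigma$. On each gap it is piecewise constant, with integer jumps given by the zeros and poles of $B$.

Fix $z$. By (4) and the gradient estimate for positive harmonic functions, $|\partial_xg(x,z)|\le C_z\operatorname{dist}(x,\Sigma)^{\tau-1}$ near $\Sigma$. Every positive power of the bounded gap lengths is summable. Summing over the gaps, we see that $g(\cdot,z)$ is locally absolutely continuous. Its derivative vanishes a.e. on $\Sigma$ and lies in $L^p(\mathbb R)$ for some $p>1$.

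By (3), the distributional Hilbert transform of $\omega_z$ is then in $L^p$. By M. Riesz's theorem, $\omega_z$ has an $L^p$ density. Using (3) and the antisymmetry of the Hilbert transform,
$$\log|F(z)|=\int\xi\,\partial_x\log|x-z|\,dx=\int\log|F|\,d\omega_z-\int\xi\,\partial_xg(x,z)\,dx.$$
Use $|B|=1$ on $\Sigma$ and (3) with $w=E_-$ to rewrite this as
$$\log|B(z)|=-2(n-m)g(z)-\int\xi\,\partial_xg(x,z)\,dx.$$
Integration by parts on each gap gives (5). ∎

### Proof of Theorem C

Let $t$ be large and $k=n-m\ge0$. If $k\ge Ct$, the power series for $e^{-itJ}$ bounds its $(n,m)$ entry by $e^{-t}$. So assume $k\le Ct$.

Put $\epsilon=t^{-10}$. Call a gap *large* if its length is at least $t^{-100/\tau}$, and *small* otherwise. There are $\nu\le t$ large gaps; let $O$ be their union. The lengths $\gamma$ of the small gaps satisfy $\sum\gamma^\tau\le t^{-50}$, so their union $S$ has $|S|\le t^{-50}$. Let
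$$Y=\{E:\operatorname{dist}(E,O)\ge1/t\}.$$

**Step 1: reduction to $Y$.** We have
$$e^{-t\epsilon}\langle\delta_n,e^{-itJ}\delta_m\rangle=\frac1\pi\int e^{-itE}\operatorname{Im}G(n,m;E+i\epsilon)\,dE.$$
Here $\pi^{-1}\operatorname{Im}G(n,m)$ is the Poisson integral of a real measure dominated by $\frac12(\mu_n+\mu_m)$. The part of $\Sigma$ within $2/t$ of $O$ has mass at most $C\nu t^{-\tau}$. So $\mathbb R\setminus Y$ contributes at most $C\nu t^{-\tau}+C\epsilon t$. It remains to bound
$$\int_Ye^{\pm itE}G(n,m;E+i\epsilon)\,dE. \tag{6}$$

**Step 2: phase and amplitude.** Let
$$\Theta(z)=\frac1\pi\int g(x)\Big(\frac1{x-z}-\frac x{1+x^2}\Big)dx,$$
so that $\operatorname{Im}\Theta=g$. Let $\Theta_0$ be the same integral restricted to $O$. On $Y$, the function $\Theta_0$ is real and
$$|\Theta(E+i\epsilon)-\Theta_0(E)|\le C|S|/\epsilon+C\epsilon t^2\le Ct^{-8}.$$

By Lemma 2,
$$G(n,m)=\sqrt{G(n,n)}\sqrt{G(m,m)}\;b\;e^{ik\Theta},$$
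where $b$ is holomorphic and $\log|b|=\frac12\sum\sigma_jg(\cdot,\zeta_j)$. We claim that on $Y+i\epsilon$,
$$|b|\le2,\qquad\int_Y|b'/b|\,dE\le C\nu. \tag{7}$$

By (4), the points $\zeta_j$ in small gaps contribute $O(t^{-30})$ to $\log|b|$ and $O(t^{-20})$ to its gradient.

For $\zeta$ in a large gap, write $g(\cdot,\zeta)$ as the Poisson integral of its boundary values. These vanish on $\Sigma$, and $\int_Sg(x,\zeta)\,dx\le C|S|^{1/2}$. Hence $g(E+i\epsilon,\zeta)$ and its horizontal derivative are $O(\epsilon t^3+\epsilon^{-2}|S|^{1/2})=O(t^{-5})$ on $Y$. By (3), its vertical derivative has $L^1(dE)$ norm at most $2\pi$. Summing over at most $2\nu$ points proves (7).

**Step 3: one interval.** Tile $Y$ by at most $C\nu\log t$ intervals $I$ with $|I|\le\operatorname{dist}(I,O)$. Fix one, and translate the energy so that $0\in I$. Put
$$p_1=\frac1\pi\int_O\frac{g(x)}{x^2}dx,\qquad p_3=\frac1\pi\int_O\frac{g(x)}{x^4}dx,\qquad R=\sqrt{p_1/p_3}\ge\frac1t .$$
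On $I$ we have $\Theta_0'\asymp p_1$ and $\Theta_0'''\asymp p_3$. (Positivity of this third derivative also underlies the periodic case [DFY].) We show that for every interval $I'\subset I$ and every $j$,
$$\Big|\int_{I'}e^{i(k\Theta_0\pm tE)}dE\Big|\le CR\,(tR)^{-1/3},\qquad |G(j,j;i\epsilon)|\le C\sqrt\nu\,R^{\tau-1}. \tag{8}$$

If $kp_1\le t/8$, the derivative of the phase is convex and has modulus at least $t/2$. The integral is then at most $C/t\le CR(tR)^{-1/3}$. Otherwise the third derivative of the phase is at least $ct/R^2$, and van der Corput's lemma applies. This proves the first bound.

For the second bound we show that a small third derivative forces the spectrum to be thick. By Cauchy–Schwarz,
$$\frac1\pi\int_O\frac{g(s)}{s^2+R^2}\,ds\ge\frac{p_1^2}{p_1+R^2p_3}=\frac{p_1}2.$$
The Poisson formula then gives $g(x+iy)\ge p_1y/6$ for $|x|\le R$ and $0<y\le R$.

Let $(u,u')$ be a component of $O\cap(-R,R)$. For $x\in(u,u')$, Harnack's inequality in a disc centred at $x$ gives
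$$g(x)\ge cp_1\min(x-u,u'-x)\ge cp_1\frac{(x-u)(u'-x)}{u'-u}.$$
Direct integration gives
$$\int_u^{u'}\frac{(x-u)(u'-x)}{(u'-u)\,x^4}\,dx=\frac16\Big(\frac1u-\frac1{u'}\Big)^2 .$$
Summing over the components, $\sum(1/u-1/u')^2\le Cp_3/p_1=CR^{-2}$. There are at most $\nu$ components, so
$$\int_Ox^{-2}dx\le C\sqrt\nu/R.$$

By (2), $|(\log G(j,j))'(iy)|\le C\sqrt\nu/R+|S|y^{-2}$. Integrate from $y=\epsilon$ to $y=R/\sqrt\nu$. The Hölder bound on $\mu_j$ gives $|G(j,j;iy)|\le Cy^{\tau-1}$ at the upper endpoint. This proves (8).

**Step 4: summation.** By (2), $\log G(j,j;E+i\epsilon)$ has variation $O(1)$ on each $I$. By (7) and (8), the amplitude $\sqrt{G(n,n)}\sqrt{G(m,m)}\,b$ is $O(t^2)$. So replacing $\Theta(E+i\epsilon)$ by $\Theta_0(E)$ changes (6) by $O(t^{-5})$.

Integration by parts and (8) bound the contribution of $I$ by
$$C\sqrt\nu\,R^\tau(tR)^{-1/3}\Big(1+\int_I|b'/b|\Big)\le C\sqrt\nu\,t^{-\tau}\Big(1+\int_I|b'/b|\Big),$$
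since $tR\ge1$ and $\tau\le1/3$. Summing over $I$ and using (7) finishes the proof. ∎

## 3. The almost Mathieu operator below the threshold

### 3.1 Standard facts

Shifting $x$ by $1/2$ changes the sign of $\lambda$. By Aubry duality, $\lambda$ and $1/\lambda$ have the same spectrum and density of states up to scaling. So we assume $0<\lambda<1$ in Sections 3 and 4. We use the following facts; see [DF] for those without a reference.

**(F1)** For $E\in\Sigma$, the Lyapunov exponent at phase $x+iy$ vanishes when $|y|\le h:=\frac1{2\pi}\log\frac1\lambda$ [A2, Appendix A]. By the Thouless formula, the Lyapunov exponent $L(z)=\int\log|z-E|\,dN(E)$ equals $g(z)$ and is continuous. By Kotani's theorem, $H_x$ is reflectionless on $\Sigma$ for a.e. $x$. Thus Lemma 1 holds for every $x$, by continuity.

**(F2)** (Duality.) Let $\hat G_\theta$ be the resolvent at coupling $1/\lambda$ and phase $\theta$. Then
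$$\Big|\int G_x(n,m;z)e^{-2\pi ikx}dx\Big|\le\lambda^{-1}\sup_\theta|\hat G_\theta(|k|,0;z/\lambda)|.$$

**(F3)** (Gap labelling.) On each gap, $N((-\infty,E])\equiv m\alpha\pmod 1$ for an integer label $m$. Distinct bounded gaps have distinct labels. The continuous map $x\mapsto[\psi_+(1):\psi_+(0)]\in\mathbb{RP}^1$ has degree $\pm m$.

**(F4)** If $q$ is one of the denominators $q_j$, then $\|k\alpha\|_{\mathbb T}>1/(2q)$ for $0<|k|<q$. Moreover, the Denjoy–Koksma inequality holds:
$$\Big|\sum_{0\le i<q}f(x+i\alpha)-q\int f\Big|\le\operatorname{Var}f.$$

For any Schrödinger operator, put $\Psi_\pm(n)=(\psi_\pm(n+1),\psi_\pm(n))$ and
$$\Gamma(n,m)=\|\Psi_+(n)\|\,\|\Psi_-(m)\|/|W|,\qquad n\ge m.$$
This is the Hilbert–Schmidt norm of $(G(n+i,m+j))_{i,j\in\{0,1\}}$, with one entry changed by $\pm1$ when $n=m$. If $\epsilon=\operatorname{dist}(z,\Sigma)$ is bounded, then $\Gamma(n,m)\le C/\epsilon$. Also $\Gamma(n,n)\ge1$. Hence
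$$\|\Psi_+(n)\|\le C\epsilon^{-1}\|\Psi_+(m)\|,\qquad\|\Psi_-(m)\|\le C\epsilon^{-1}\|\Psi_-(n)\|\qquad(n\ge m). \tag{9}$$

In the rest of Section 3 we assume $\lambda<e^{-2\beta}$. In particular $\beta<\infty$.

### 3.2 Analyticity in the phase and gap decay

The next lemma is the only place where the exact threshold is used. It combines Lagrange interpolation, as in [J], with the idea from [DT] that growth of transfer matrices forces decay of the resolvent.

**Lemma 3.** *There is $y_0>0$ with the following property. If $0<\epsilon=\operatorname{dist}(z,\Sigma)\le4$, then each function $x\mapsto G_x(n,m;z)$ extends holomorphically to $|\operatorname{Im}x|\le y_0$ and is bounded there by $C\epsilon^{-4}$.*

*Proof.* Let $\omega=e^{2\pi i\alpha}$ and $S_j=\prod_{l=1}^j|1-\omega^l|$. Following Hardy and Littlewood, we use Euler's identity
$$\sum_{j\ge0}\frac{w^j}{\prod_{l=1}^j(1-\omega^l)}=\exp\sum_{l\ge1}\frac{w^l}{l(1-\omega^l)}.$$
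Both sides are the formal power series solving $f(\omega w)=(1-w)f(w)$ with $f(0)=1$. The right side converges for $|w|<e^{-\beta}$. Hence $S_j\ge c_\eta e^{-(\beta+\eta)j}$ for every $\eta>0$.

Now work with coupling $1/\lambda$ and energy $z/\lambda$. Let $A_j(\theta)$ be the transfer matrix taking $\Psi(0)$ to $\Psi(j)$. The upper left entry $P(\theta)$ of $A_k(\theta)$ is a trigonometric polynomial of degree $k$, whose top coefficient has modulus $\lambda^{-k}$. Lagrange interpolation at $\theta+j\alpha$, $0\le j\le2k$, gives
$$\lambda^{-k}\le\sum_{j=0}^{2k}\frac{|P(\theta+j\alpha)|}{S_jS_{2k-j}}.$$
We have $|P(\theta+j\alpha)|\le\|A_{j+k}(\theta)\|\,\|A_j(\theta)\|$. Since $\lambda^{-1}>e^{2\beta}$, it follows that
$$\max_{0\le j\le3k}\|A_j(\theta)\|\ge ce^{ck}\qquad\text{for all }\theta\text{ and }k\ge 0.$$

Normalize $\|\Psi_\pm(0)\|=1$. Then $1/|W|=\Gamma(0,0)\le C/\epsilon$, and (9) gives
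$$\|A_j\|\le\frac{\|\Psi_+(j)\|+\|\Psi_-(j)\|}{|W|}\le C\epsilon^{-3}\|\Psi_-(j)\|.$$
So for $0\le j\le k$,
$$\Gamma(k,0)=\frac{\Gamma(k,j)}{\|\Psi_-(j)\|}\le \frac{C\epsilon^{-4}}{\|A_j\|}.$$
Thus $|\hat G_\theta(k,0)|\le C\epsilon^{-4}e^{-ck}$. Now apply (F2). ∎

**Lemma 4.** *The bounded gap with label $m$ has length $\gamma_m\le Ce^{-c|m|}$. In particular, $\nu(\delta)\le C\log(1/\delta)$ for small $\delta$.*

*Proof.* Let $E$ be the midpoint of the gap. By (F3), each of $G_x(0,0;E)$ and $G_x(1,0;E)$ has at least $|m|$ zeros $x\in\mathbb T$. The identity
$$G_x(1,0)+G_{x-\alpha}(1,0)+(2\lambda\cos2\pi x-E)\,G_x(0,0)=1$$
shows that one of these two functions has supremum at least $c$ on $\mathbb T$. By Lemma 3 and Jensen's formula, that function has at most $C\log(C\gamma_m^{-4})$ zeros on $\mathbb T$. ∎

### 3.3 Uniform decay of the resolvent

From now on $E\in\Sigma$, $z=E+i\epsilon$ and $g=g(z)$. All $o(\cdot)$ terms are uniform in $E$, $x$, $n$ and $m$.

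**Lemma 5.** *As $\epsilon\to0$,*
$$\epsilon\,|G_x(n,m;z)|\le\epsilon^{-o(1)}\,g\,e^{-g|n-m|/2}.$$

*Proof.* Put $s_+(n)=\sum_{k>n}|\psi_+(k)|^2$ and $s_-(n)=\sum_{k\le n}|\psi_-(k)|^2$. The block $(G(n,m))_{n>0\ge m}$ has rank one and norm at most $1/\epsilon$. So $\sqrt{s_+(0)s_-(0)}\le|W|/\epsilon$.

We also have $\|\Psi_\pm(0)\|^2\le C\big(s_\pm(0)-s_\pm(\pm2)\big)$. Using $1-y\le\log(1/y)$, we get
$$\epsilon\,\Gamma_x(0,0)\le C\log\frac{s_+(0)}{s_+(2)}+C\log\frac{s_-(0)}{s_-(-2)}.$$
Each logarithm has mean $4g$ over $x$, because $\psi_\pm$ decay at the rate $L(z)=g$.

Let $u_n(x)=\log\Gamma_x(n,0)$ for $n\ge0$. By Jensen's inequality, $0\le\int u_0\le\log(Cg/\epsilon)$. Moreover,
$$\int u_n=\int u_0-ng,\qquad|u_n(x+\alpha)-u_n(x)|\le C\quad(x\in\mathbb T).$$
By Lemma 3, $u_n$ extends subharmonically to $|\operatorname{Im}x|<y_0$, where it is at most $C\log(1/\epsilon)$.

Put $M=\log(1/\epsilon)+ng$. The Riesz representation [GS, Lemma 2.2] writes $u_n$ on $\mathbb T$ as $\int\log|e^{2\pi ix}-\zeta|\,d\sigma(\zeta)$ plus a function of $C^1$ norm at most $CM$. Here $\sigma\ge0$ has mass at most $CM$.

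Replace the kernel by $\log\max(|e^{2\pi ix}-\zeta|,\eta)$. This gives a majorant of $u_n$ with variation at most $CM/\eta$ and mean at most $\int u_n+C\eta M$. Average over $q$ shifts, where $q$ is a denominator, and use (F4) with $\eta=q^{-1/2}$. We obtain
$$\sup_{\mathbb T}u_n\le\log(Cg/\epsilon)-ng+Cq+CMq^{-1/2}.$$
Since $q$ can be any large fixed denominator, the lemma follows. ∎

### 3.4 Hölder continuity

Let $T=\epsilon\operatorname{Im}(H_x-z)^{-1}$. This is a positive operator, and $\|T\|=1$ because $E\in\Sigma$. Its mean diagonal entry is
$$D=D(E,\epsilon)=\int\frac{\epsilon^2\,dN(y)}{(y-E)^2+\epsilon^2}\ge c\epsilon^2.$$
The function $D$ increases with $\epsilon$, and $g=\int_0^\epsilon D(E,r)\,dr/r$.

Put $\bar D(X)=\sup_{E\in\Sigma}D(E,e^{-X})$. Since $g$ is continuous and vanishes on $\Sigma$,
$$\bar D(X)\le\frac2X\sup_{E\in\Sigma}g(E+ie^{-X/2})=o(1/X). \tag{10}$$

Long intervals of empty scales make $D/g$ small. Precisely, if $s\in(s_1,s_2)\subset\mathcal B_E$ and $\epsilon=e^{-s}$, then
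$$\frac Dg\le\frac2{s_2-s}+2e^{-(s-s_1)}. \tag{11}$$
To see this, let $D_0=N([E-e^{-s_2},E+e^{-s_2}])$. Then $g\ge D_0(s_2-s)/2$. The rest of $\Sigma$ lies at distance at least $r=e^{-s_1}$ from $E$, so it contributes at most $2(\epsilon/r)^2D(E,r)$ to $D$. The function $g(E+iy)/y$ decreases in $y$, so $D(E,r)\le g(E+ir)\le(r/\epsilon)g$. This proves (11).

Choose $b_0\ge1$ with $\log q_{j+1}\le b_0q_j$ for all $j$. Call $X$ *admissible* if some denominator $q$ satisfies
$$q\ge X/(8b_0),\qquad q\,\bar D(X)\le\rho.$$
Here $\rho\le1/8$ is a small constant, fixed in the next proof.

**Lemma 6.** *Let $X$ be large and admissible, with $q$ as above. Let $e^{-4X}\le\epsilon\le e^{-X}$.*

1. *The sum of $T(n,n)$ over any $\ell$ consecutive sites is at most $C(\ell+q)D$.*
2. *At most $C$ gaps of length at least $e^{-40X}$ meet $[E-e^{-X},E+e^{-X}]$.*
3. *The set $\mathcal B_E\cap[X,4X]$ is the union of a set of measure at most $1$ and at most $C_1$ intervals, each of length $o(X)$.*

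*Proof.* (1) By Lemma 3, $f(x)=T_x(0,0)\ge0$ is within $\epsilon^2$, in $C^1$ norm, of a trigonometric polynomial of degree $CX$. Bernstein's inequality in $L^1$ gives $\operatorname{Var}f\le CXD\le CqD$. Apply (F4) to blocks of $q$ sites.

(2) By Lemma 4, these gaps have labels $O(X)$. The interval has $N$-measure at most $2\bar D(X)\le1/(4q)$. By (F3) and (F4), distinct labels therefore differ by at least $q\ge X/(8b_0)$.

(3) The gaps shorter than $e^{-40X}$ have total length at most $CXe^{-40X}$. They account for a subset of $[X,4X]$ of measure at most $1$. Each pair of gaps from (2) accounts for at most one interval. It remains to bound the lengths of these intervals.

Fix $\eta>0$ and let $\ell=\eta X/g$. By Lemma 5 and Schur's test, the part of $T$ with $|n-m|>\ell$ has norm at most $e^{o(X)-\eta X/2}\le\frac12$.

For the remaining part, use $|T(n,m)|\le\sqrt{T(n,n)T(m,m)}$. Schur's test with weights $\sqrt{T(m,m)}$, together with (1), bounds its norm by $C(\ell+q)D$. Since $\|T\|=1$,
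$$\tfrac12\le C\eta XD/g+C\rho,$$
where $C$ is independent of $\eta$ and $\rho$. Fix $\rho$ with $C\rho\le\frac14$. As $\eta$ is arbitrary, $g/D=o(X)$. Now apply (11) at the midpoint of each interval. ∎

We now iterate. By (10), every large denominator $X=q$ is admissible.

If $X$ is large and admissible, Lemma 6 gives $|\mathcal B_E\cap[0,4X]|\le X+o(X)$. Lemma 1, averaged over $x$, then gives $\bar D(4X)\le e^{-X}$. The largest denominator $q\le e^{X/2}$ satisfies $q\ge X/(2b_0)$. Hence $4X$ is admissible.

By induction and Lemma 6, $|\mathcal B_E\cap[0,X]|=o(X)$ uniformly in $E$. By Lemma 1, the measures $\mu_n$ and $N$ are uniformly Hölder with every exponent below $1/2$. The Thouless formula then gives $g(w)\le C\operatorname{dist}(w,\Sigma)^{1/3}$.

Theorem C with $\tau=1/3$, together with Lemma 4, proves **Theorem A(a)**. We have also proved all of Theorem B(a) except homogeneity.

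### 3.5 Homogeneity

We now know that $\bar D(X)\le e^{-X/4}$ for large $X$. Taking the largest denominator $q\le e^{X/8}$ shows that every large $X$ is admissible, with $q\bar D(X)\to0$.

We claim that $|\mathcal B_E\cap[2X,4X]|\le C$, uniformly in $E$ and $X$. This implies homogeneity. Indeed, for large $X$, a subset of $[2X,2X+C+1]$ of measure at least $1$ then lies outside $\mathcal B_E$. So $\Sigma$ fills a fixed proportion of $[E-e^{-2X},E+e^{-2X}]$.

Suppose the claim fails along a sequence of pairs $(E,X)$; then $X\to\infty$. Pass to a subsequence along which each interval in Lemma 6(3) has either bounded or diverging length. Some diverging interval meets $[2X,4X]$, and all the lengths are $o(X)$.

So there is a diverging interval $(s_1,s_2)$ immediately preceded, inside $[X,4X]$, by a stretch of length $X/(2C_1)$ that meets no diverging interval. On this stretch $\mathcal B_E$ has bounded measure. Put $r=e^{-s_1}$ and $r'=re^{X/(2C_1)}\le e^{-X}$. Then, for some constant $C_2$,
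$$\big|\Sigma\cap\{\varrho\le|y-E|\le C_2\varrho\}\big|\ge\varrho\qquad(r\le\varrho\le r'/C_2). \tag{12}$$

Fix a large $\kappa$, and take $\epsilon=r/\kappa$ and $z=E+i\epsilon$. The constants below do not depend on $\kappa$.

The set in (12) with $\varrho=r$ has capacity at least $r/4$. By (3) for that set and monotonicity of Green functions, $g(w,z)\le C\log\kappa$ whenever $|w-z|\ge\epsilon$.

By the maximum principle, $\sup_{|w-E|\ge\varrho}g(w,z)$ drops by a fixed factor across each of $cX$ disjoint annuli supplied by (12). This is the usual Wiener-type estimate. Hence $g(w,z)\le Ce^{-cX}\log\kappa$ for $|w-E|\ge r'$.

Now fix a reflectionless phase $x$ and estimate the sum in (5). Gaps shorter than $e^{-40X}$ contribute $o(1)$, by (4) with $\tau=1/3$. There are $O(X)$ other gaps, and by Lemma 6(2) at most $C$ of them meet $[E-r',E+r']$. Therefore
$$\sum_jg(z,\zeta_j)\le C\log\kappa.$$

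By (12) and $\xi_n=\frac12$ on $\Sigma$, we have $\arg G(n,n;z)\in[c/\kappa,\pi-c/\kappa]$. So $\epsilon|G(n,n;z)|\le C\kappa\,T(n,n)$. Lemma 2 and positivity of $T$ now give
$$|T(n,m)|\le\sqrt{T(n,n)T(m,m)}\;\min\big(1,\kappa^Ce^{-g|n-m|}\big).$$
Apply Schur's test as before, using Lemma 6(1) on blocks of length $\lceil Cg^{-1}\log\kappa\rceil$. This gives
$$1\le C\big(g^{-1}\log\kappa+q\big)D.$$
Since $qD\to0$, we get $D/g\ge c/\log\kappa$. But (11) gives $D/g\le2/\kappa+o(1)$. For large $\kappa$ this is a contradiction, and **Theorem B(a)** is proved. ∎

## 4. Above the threshold

Assume $e^{-2\beta}<\lambda<1$ and let $E^+=\max\Sigma$. We prove that for some $\theta>0$,
$$L(E^++\epsilon)\ge\big(\log(1/\epsilon)\big)^{-1/\theta}\quad\text{along a sequence }\epsilon\to0. \tag{13}$$
As in [ALSZ], the mechanism is the slow modulation of a band edge. To reach the sharp threshold we must include the first-order correction $E_1$ below, which is familiar from semiclassical analysis as the Rammal–Wilkinson term.

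Fix $b$ with $\frac12\log\frac1\lambda<b<\beta$. Take a sequence of convergents $p/q$ for which $\delta=\alpha-p/q$ satisfies $|\delta|\le e^{-bq}$. Write $f_1\preceq f_2$ if $|f_1|\le e^{o(q)}f_2$. Put $v(x)=2\lambda\cos2\pi x$.

**Step 1: the periodic problem.** By (F1) and the uniform subadditive ergodic theorem [F], for each $\eta>0$ there is a $k$ such that the $k$-step transfer matrix at $(\alpha,E^+)$ has norm less than $e^{\eta k}$ on $|\operatorname{Im}x|\le h$. This condition is open in frequency and energy. So at frequency $p/q$ and energies $E^++o(1)$, all transfer matrices and Dirichlet determinants of length at most $q$ are $\preceq1$ on this strip.

Let $(Uu)_j=u_{j+1}$ be the cyclic shift on $\mathbb C^q$, and put
$$\mathcal H(x)=U+U^{-1}+\operatorname{diag}\big(v(x+jp/q)\big).$$
Chambers' formula states that
$$\det(E-\mathcal H(x))=\Delta(E)-2\lambda^q\cos2\pi qx,$$
where the polynomial $\Delta$ does not depend on $x$. This determinant also equals the trace of the $q$-step transfer matrix minus $2$.

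For real $x$, the top eigenvalue $E_0(x)$ is simple and has a positive unit eigenvector $u(x)$. Its projection is
$$\Pi=uu^{\mathsf T}=\operatorname{adj}(E_0-\mathcal H)/\Delta'(E_0).$$
A diagonal entry of the adjugate is a Dirichlet determinant. For $j\ne k$, the $(j,k)$ entry is the sum of the Dirichlet determinants of the two open arcs between $j$ and $k$. All these determinants are positive at $E_0$, and an empty arc contributes $1$. Hence
$$u_ju_{j+1}\ge1/\Delta'(E_0),\qquad\text{and so}\qquad\Delta'(E_0)\ge1.$$

It follows that $E_0$ oscillates by $O(q\lambda^q)$. By continuity of the spectrum in the frequency [AMS], $E_0(x)=E^++o(1)$. Cauchy's estimates then give $\Delta',\Delta''\preceq1$ within $1/q$ of $E_0(0)$. In particular, $1/u_j\preceq1$.

The reduced resolvent $Q=(E_0-\mathcal H)^{-1}(1-\Pi)$ is positive and has trace $\Delta''(E_0)/(2\Delta'(E_0))\preceq1$. By perturbation theory, $u$, $Q$ and their first two $x$-derivatives are $\preceq1$.

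On $|\operatorname{Im}x|\le3h/4$ we have $|\lambda^q\cos2\pi qx|\le\lambda^{q/4}$. By the inverse function theorem, $E_0$ and $\Pi$ extend holomorphically to this strip, with $|\Delta'(E_0)|\ge\frac12$ and $\Pi\preceq1$. Define
$$E_1=\langle u,(U-U^{-1})u'\rangle=\operatorname{tr}\big(\Pi(U-U^{-1})\Pi'\big).$$
This function is holomorphic and $\preceq1$ on $|\operatorname{Im}x|\le h/2$. It is $1/q$-periodic, because $u(x+p/q)=Uu(x)$. Its Fourier series therefore shows that its oscillation on $\mathbb R$ is $\preceq\lambda^{q/2}$.

Put $\kappa=2\lambda^q/\Delta'(E_0(0))=\lambda^qe^{o(q)}$. Since $|\delta|$ is exponentially smaller than $\lambda^{q/2}$, there is a constant $E_*$ such that
$$E_0(x)+\delta E_1(x)=E_*+\kappa\cos2\pi qx+o(\kappa),\qquad x\in\mathbb R.$$

**Step 2: an approximate ground state.** Put $w=Q(U-U^{-1})u'$ and $F(x)=u_0(x)+\delta w_0(x)$. Then $F>0$, and both $F$ and $1/F$ are $\preceq1$.

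By covariance, $F(x\pm\alpha)=(u+\delta w)_{\pm1}(x\pm\delta)$. Also $\mathcal Hw+(U-U^{-1})u'=E_0w+E_1u$. Taylor expansion gives
$$F(x+\alpha)+F(x-\alpha)+v(x)F(x)=V(x)F(x),$$
where $V-E_0-\delta E_1\preceq\delta^2$. Thus $V(x)=E_*+\kappa\cos2\pi qx+o(\kappa)$.

Write $F_n=F(x+n\alpha)$ and $V_n=V(x+n\alpha)$. For finitely supported real $\chi$,
$$\langle\chi F,H_x\chi F\rangle=\sum_nV_n\chi_n^2F_n^2-\sum_nF_nF_{n+1}(\chi_{n+1}-\chi_n)^2. \tag{14}$$
As a function of $n$, $\cos2\pi q(x+n\alpha)=\cos2\pi(qx+nq\delta)$ has period $\ell=1/(q|\delta|)$. Note that $e^{o(q)}\ell^{-2}=o(\kappa)$.

Take $\chi$ to be a tent function on an interval of length about $\ell/4$ where this cosine is at least $\frac12$. Then (14) gives $E^+\ge E_*+\kappa/3$.

On the other hand, every block of $2\ell$ sites contains an interval $\Lambda$ of length at least $\ell/3$ where the cosine is nonpositive. By (14), the restriction of $H_x$ to $\Lambda$ satisfies
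$$H_\Lambda\le E_*+o(\kappa)\le E^+-\kappa/4.$$

**Step 3: tunnelling.** Let $s=\sqrt\kappa/4$. Conjugating $H_\Lambda$ by $e^{\pm sn}$ changes its self-adjoint part by at most $2(\cosh s-1)\le\kappa/8$. This gives the Combes–Thomas bound
$$|(H_\Lambda-z)^{-1}(n,m)|\le8\kappa^{-1}e^{-s|n-m|},\qquad z\ge E^+.$$
Since $\ell\ge e^{bq}/q$, there is $\theta>0$ such that $s\ell\ge\ell^{2\theta}$ for large $q$. In particular $\kappa^{-1}\le\ell^2$.

Take $\epsilon=\exp(-\ell^\theta)$ and $z=E^++\epsilon$. Use the Combes–Thomas bound to estimate $\psi_+$ at the middle of $\Lambda$ by its two boundary values. Use (9) before and after. This gives, for every $n$,
$$\|\Psi_+(n+\lceil3\ell\rceil)\|\le C\epsilon^{-2}\ell^2e^{-c\ell^{2\theta}}\|\Psi_+(n)\|.$$
Hence $L(z)\ge1/\ell$ for large $q$, which is (13).

**Step 4: conclusion.** Since $L(E^+)=0$, the Thouless formula gives
$$L(E^++\epsilon)=\int_0^\infty N([E^+-r,E^+])\,\frac{\epsilon\,dr}{r(r+\epsilon)}.$$
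Let $A>1+1/\theta$. A bound $N([E^+-r,E^+])\le C(\log\frac1r)^{-A}$ for small $r$ would give $L(E^++\epsilon)\le C(\log\frac1\epsilon)^{1-A}$. This contradicts (13), so no such bound holds. In particular, $N$ is not Hölder.

By (1), averaged over $x$, the estimate $\Phi(t)\le C(\log t)^{-A}$ would imply such a bound. So it fails too.

Finally, the Green function of a homogeneous set is Hölder continuous, whereas $g=L$ is not, by (13). This proves **Theorems A(b) and B(b)**. ∎

## 5. Proof of Corollary D

**Cases 1 and 2.** In both cases $L=0$ on $\Sigma$, the gap with label $m$ has length at most $Ce^{-c|m|}$, and $N$ is Hölder with some exponent.

In case 1, gap decay and homogeneity are given by [LYZZ, Theorem 1.4], as applied to subcritical potentials in their Theorem 1.6. Homogeneity makes $g$, and hence $N$, Hölder. In case 2, the three facts come from [E], [LYZZ, Theorem 1.2] and [H].

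Thus $\nu(\delta)\le C(\log\frac1\delta)^d$. By Kotani's theorem, the operator is reflectionless for a.e. phase.

Gaps of length at least $e^{-10X}$ have labels $O(X)$. By the arithmetic hypothesis and Hölder continuity of $N$, they are at distance at least $e^{-o(X)}$ from one another. So for large $X$, at most one of them meets $[E-e^{-X},E+e^{-X}]$. The shorter gaps have total length at most $CX^de^{-10X}$. It follows that $|\mathcal B_E\cap[X,4X]|\le1$.

Lemma 1 and the Thouless formula now give the hypotheses of Theorem C with $\tau=1/3$. Since $\Phi$ does not depend on the phase, the bound holds for all phases.

**Case 3.** By definition, there are $q_k$-periodic Jacobi matrices $J_k$, with $q_k\mid q_{k+1}$, such that $e^{\eta q_{k+1}}\|J-J_k\|\to0$ for every $\eta>0$. The operator $J$ is reflectionless and its spectrum is homogeneous [FL; Go, Proposition 3.2]. Its Lyapunov exponent therefore equals $g$ [SY].

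For small $\delta$, let $k$ be the least index with $\|J-J_k\|\le\delta$. Then $q_k=o(\log\frac1\delta)$ and $\nu(3\delta)\le q_k+1$.

The bands of $J_k$ have length at least $e^{-Cq_k}$ [BDFY, Theorem A.1]. By Lemma 1, the spectral measures of $J_k$ are $\frac12$-Hölder with constant $e^{Cq_k}$. Taking $\delta=(\operatorname{Im}z)^2$, the resolvent identity gives
$$|G(n,n;z)|\le(\operatorname{Im}z)^{-1/2-o(1)}.$$
So $\mu_n$, $N$ and $g$ are Hölder with exponent $1/3$, and Theorem C applies. ∎
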